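\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\reg}{reg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
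\newtheorem{nota}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title[Liftability and $F$-splitting of Fano varieties]{Liftability and $F$-splitting of Fano varieties of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Fano variety of dimension $n\geq 3$ in characteristic $p$ such that $X$ lifts modulo $p^2$ and $|-K_X|$ is base point free.
We prove that $X$ is globally $F$-regular if $p>2n(n-1)$, and quasi-$F$-split if $p>2n(n-2)$.
Each bound is optimal whenever the preceding integer is a prime number.
Moreover, we show that a rational cone singularity over a liftable smooth variety with a free polarisation is $F$-rational as soon as $p$ exceeds a bound which depends only on the dimension.
To this end, we establish an effective Bott vanishing theorem by using the Hochschild complex of the section ring.
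\end{abstract}

\subjclass[2020]{14J45, 13A35, 14F17, 13D03}
\keywords{Fano varieties, Liftability, (quasi-)$F$-split, $F$-rational, Bott vanishing, Positive characteristic}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kawakami and Tanaka proved that every smooth Fano threefold over an algebraically closed field $k$ of characteristic $p>0$ lifts to $W(k)$ (\cite{KT1}, \cite{KT2}).
If its Picard group is not generated by the canonical class, then they also showed that it is quasi-$F$-split, and $F$-split when $p>5$.
They left open whether there is a non-$F$-split smooth Fano threefold with $p\geq 13$.
Tanaka has since proved that there is none, and that quasi-$F$-splitting always holds for $p>5$ \cite{Tan26}.
In this paper, we obtain such bounds in every dimension.

\begin{theo}\label{intro-main}
Let $X$ be a smooth Fano variety of dimension $n\geq 3$ over an algebraically closed field $k$ of characteristic $p>0$.
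Assume that $X$ lifts to $W_2(k)$.
Take a positive integer $a$ such that $|-aK_X|$ is base point free.
Then the following hold.
\begin{enumerate}
\item If $p>2an(n-1)$, then $X$ is globally $F$-regular, and hence $F$-split.
\item If $p>2an(n-2)$, then $X$ is $2$-quasi-$F$-split.
\end{enumerate}
\end{theo}

These bounds involve neither the degree nor the Picard number of $X$, and the proof uses no classification.
For $(n,a)=(3,1)$, they become $p>11$ and $p>5$, so that we get a new proof of the above theorem of Tanaka (Corollary \ref{c-threefold}).

In \cite{KT2}, liftability is mostly deduced from quasi-$F$-splitting.
Theorem \ref{intro-main} gives the opposite implication in an explicit range of characteristics.

\begin{theo}\label{intro-equiv}
Let $X$ be a smooth Fano variety of dimension $n\geq 3$ over an algebraically closed field $k$ of characteristic $p>0$.
Assume that $|-aK_X|$ is base point free for an integer $a>0$ with $p>2an(n-1)$.
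Then the following are equivalent.
\begin{enumerate}
\item $X$ lifts to $W(k)$.
\item $X$ lifts to $W_2(k)$.
\item Akizuki--Nakano vanishing holds on $X$.
\item $H^2(X,T_X)=0$.
\item $X$ is quasi-$F$-split.
\item $X$ is $F$-split.
\item $X$ is globally $F$-regular.
\end{enumerate}
\end{theo}

\begin{rem}\,
\begin{enumerate}
\item If $p=2n(n-1)-1$ (resp.\ $p=2n(n-2)-1$), then there is an $n$-dimensional liftable smooth Fano variety with $|-K_X|$ base point free which is not $F$-split (resp.\ not quasi-$F$-split). See Example \ref{e-sharp}.
For instance, the optimal condition for $F$-splitting in the case $(n,a)=(4,1)$ is $p>23$.
For every $p\geq 5$, there is a non-$F$-split example of dimension less than $\sqrt p+2$ (Example \ref{e-every-p}).
\item Every quasi-$F$-split smooth variety lifts to $W_2(k)$ (\cite{Yob19}, \cite{AZ21}), so the liftability in Theorem \ref{intro-main} is a necessary condition for the conclusion.
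We do not know whether it is automatic in the above range.
There are smooth Fano varieties which violate Kodaira vanishing (\cite{Tot19}, \cite{WW26}), but these examples satisfy $p<\dim X$.
\item We do not prove a bound on $a$ in terms of $n$.
If $X$ satisfies the conclusion of Fujita's freeness conjecture, then we may take $a=n$.
\end{enumerate}
\end{rem}

\subsection{Fano indices and anti-canonical rings}

The bounds become smaller when the Fano index is large or the anti-canonical ring is generated in low degrees.

\begin{theo}\label{intro-refined}
Let $X$ be a smooth Fano variety of dimension $n\geq 3$ over an algebraically closed field $k$ of characteristic $p>n$.
Assume that $X$ lifts to $W_2(k)$.
Set $R\coloneqq\bigoplus_{m\geq 0}H^0(X,\MO_X(-mK_X))$.
\begin{enumerate}
\item Assume that $-K_X\sim rH$, where $1\leq r\leq n-1$ and $|H|$ is base point free.
Then $X$ is globally $F$-regular if $r(p+1)>2(n-1)(n+1-r)$, and $2$-quasi-$F$-split if $r(p+1)>2(n-2)(n+1-r)$.
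\item Assume that $|-K_X|$ is base point free and the $k$-algebra $R$ is generated in degrees $\leq w$.
Then $X$ is globally $F$-regular if $p>(n-1)(n+w)$, and $2$-quasi-$F$-split if $p>(n-2)(n+w)$.
\item Assume that $R$ is a Koszul algebra.
Then $X$ is globally $F$-regular if $p>2(n-1)$.
\end{enumerate}
\end{theo}

For each of the two inequalities in (1), there are counterexamples attaining equality in infinitely many dimensions (Example \ref{e-sharp}).

\subsection{$F$-rationality}

Hara \cite{Har98} and Mehta--Srinivas \cite{MS97} proved that a rational singularity in characteristic zero becomes $F$-rational modulo almost all primes.
The excluded primes depend on the singularity.
For the following class of cones, which is unbounded in each dimension, we obtain a uniform result.

\begin{theo}\label{intro-F-rational}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $p>2n(n-1)$.
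Assume that $X$ lifts to $W_2(k)$.
Let $H$ be an ample Cartier divisor such that $|H|$ is base point free and
\[
H^j(X,\MO_X(mH))=0\qquad\text{for all } j>0 \text{ and } m\geq 0.
\]
Then $\bigoplus_{m\geq 0}H^0(X,\MO_X(mH))$ is $F$-rational.
\end{theo}

For general cones, Huneke and Smith conjectured that Frobenius acts injectively on the negative part of the top local cohomology in large characteristic \cite{HS97}.
This was also settled in \cite{Har98} and \cite{MS97}.
The following is an effective form.

\begin{theo}\label{intro-injective}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $p>n$.
Assume that $X$ lifts to $W_2(k)$.
Let $H$ be an ample Cartier divisor such that $|H|$ is base point free, and take an integer $s\geq 2$ such that $(s-n)H-K_X$ is ample.
Then
\[
F\colon H^n(X,\MO_X(-A))\to H^n(X,\MO_X(-pA))
\]
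is injective for every ample Cartier divisor $A$ such that $pA-K_X-2(n-1)sH$ is ample.
\end{theo}

\begin{rem}
We compare the above theorems with earlier results.
\begin{enumerate}
\item Smith proved that a given Fano variety in characteristic zero is globally $F$-regular modulo almost all primes \cite{Smi00}.
Schwede and Smith extended this to log Fano pairs \cite{SS10}.
These results give no explicit bound.
\item Effective bounds were obtained by Fedder for graded complete intersections \cite{Fed87}, and by Bhatt--Singh for hypersurfaces \cite{BS15}.
Their proofs are based on the defining equations.
\end{enumerate}
\end{rem}

\subsection{Strategy of the proof of Theorem \ref{intro-main}}

Let us explain the case $a=1$ of Theorem \ref{intro-main}(1).
We start from Hara's argument with the Cartier operator \cite{Har98}.
Together with the vanishing theorem of Deligne--Illusie--Raynaud, it reduces the $F$-splitting of $X$ to
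\[
H^{n-i}(X,\Omega_X^i(-pK_X))=0\qquad\text{for } 0\leq i\leq n-1.
\]
Akizuki--Nakano vanishing just misses these groups.
In \cite{Har98}, they are handled by Serre vanishing, which is the source of the ineffectivity.
In \cite[Section 6]{KT2}, they are computed for several families of threefolds by using an explicit ambient fourfold.
Our replacement is the following theorem.

\begin{theo}\label{intro-Bott}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$.
Assume either that $k$ is of characteristic zero, or that $k$ is of characteristic $p>n$ and $X$ lifts to $W_2(k)$.
Let $H$ be an ample Cartier divisor such that $|H|$ is base point free, and take an integer $s\geq 2$ such that $(s-n)H-K_X$ is ample.
Fix $i\geq 0$ and $j>0$.
Then
\[
H^j(X,\Omega_X^i(D))=0
\]
for every Cartier divisor $D$ such that $D-K_X-s(n+i-j)H$ is ample.
\end{theo}

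The last ampleness can not be weakened to nefness (Example \ref{e-sharp}).
The proof consists of three steps, in which $R$ denotes the section ring of $H$.
\begin{enumerate}
\item[(A)] By taking a Noether normalisation of $R$, we show that $\Tor^R_l(k,k)$ is concentrated in degrees $\leq ls$.
This estimate is independent of the embedding dimension of $R$.
\item[(B)] The Hochschild complex of $R$ is a complex of free $R$-modules whose fibre at the vertex computes $\Tor^R(k,k)$.
Outside the vertex, its homology consists of differential forms.
For $p>n$, an Adams operation separates $\Omega^1$ from $\Omega^2,\ldots,\Omega^n$.
This yields a resolution of the cotangent sheaf of the cone, of sufficient length, by line bundles whose degrees are controlled by (A).
\item[(C)] We take tensor powers of this resolution and apply Kodaira vanishing.
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}\label{ss-notation}

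We fix the following notation and terminology.
\begin{enumerate}
\item We work over an algebraically closed field $k$.
Its characteristic is $p>0$, except in Sections \ref{s-resolution} and \ref{s-Bott} and Theorem \ref{intro-Bott}, where characteristic zero is allowed.
The letter $F$ stands for the absolute Frobenius morphism.
\item A {\em variety} is an integral separated scheme of finite type over $k$.
A {\em smooth Fano variety} is a smooth projective variety $X$ such that $-K_X$ is ample.
\item We write $\cF(D)\coloneqq\cF\otimes\MO_X(D)$ for a coherent sheaf $\cF$ and a Cartier divisor $D$.
\item We say that {\em Akizuki--Nakano vanishing holds} on an $n$-dimensional smooth projective variety $X$ if $H^j(X,\Omega^i_X(-A))=0$ whenever $i+j<n$ and $A$ is an ample Cartier divisor.
By Serre duality, this is equivalent to $H^j(X,\Omega^i_X(A))=0$ for $i+j>n$.
In particular, it includes Kodaira vanishing.
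\item For an ample Cartier divisor $H$, we set $R(X,H)\coloneqq\bigoplus_{m\geq 0}H^0(X,\MO_X(mH))$.
We say that $\MO_X$ is {\em $s$-regular} with respect to $H$ if $H^j(X,\MO_X(mH))=0$ for all $j>0$ and $m\geq s-j$.
\item For a finitely generated graded module $M$ over a standard graded polynomial ring $S$, its Castelnuovo--Mumford regularity is denoted by $\reg_S M$.
Recall that $M$ is generated in degrees $\leq\reg_S M$, and that an exact sequence $0\to M'\to M\to M''\to 0$ gives
\begin{equation}\label{e-reg}
\reg_S M'\leq\max\{\reg_S M,\ \reg_S M''+1\}.
\end{equation}
\end{enumerate}

We use liftability only through the following theorem.

\begin{thm}[{\cite[Corollaire 2.8]{DI87}}]\label{t-DI}
Let $X$ be a smooth projective variety which lifts to $W_2(k)$.
If $p>\dim X$, then Akizuki--Nakano vanishing holds on $X$.
\end{thm}

\subsection{Cartier operators}

Let $X$ be a smooth variety.
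The iterated Cartier operator defines locally free $\MO_X$-submodules $B_m\Omega^i_X\subset Z_m\Omega^i_X\subset F^m_*\Omega^i_X$ with $Z_0\Omega^i_X=\Omega^i_X$.
For $m\geq 1$, they fit into exact sequences
\begin{gather}
0\to\MO_X\to F_*\MO_X\to B_1\Omega^1_X\to 0,\label{e-F}\\
0\to B_m\Omega^i_X\to Z_m\Omega^i_X\to\Omega^i_X\to 0,\label{e-B}\\
0\to Z_m\Omega^i_X\to F_*Z_{m-1}\Omega^i_X\to B_1\Omega^{i+1}_X\to 0.\label{e-Z}
\end{gather}
See \cite[(2.15.1) and Lemma 2.16]{KTTWYY} or \cite[Subsection 2.2]{KT2}.

\subsection{$F$-splitting and quasi-$F$-splitting criteria}

A smooth variety $X$ is called {\em $m$-quasi-$F$-split} if the restriction $W_m\MO_X\to\MO_X$ factors $W_m\MO_X$-linearly through $F\colon W_m\MO_X\to F_*W_m\MO_X$ \cite{Yob19}.
Equivalently, the exact sequence of $\MO_X$-modules
\begin{equation}\label{e-Q}
0\to\MO_X\to Q_{X,m}\to B_m\Omega^1_X\to 0
\end{equation}
splits, where $Q_{X,m}$ is the pushout of these two maps \cite{KTTWYY}.
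We call $X$ {\em $F$-split} if this holds for $m=1$, and {\em quasi-$F$-split} if this holds for some $m$.
For global $F$-regularity, we refer to \cite{Smi00} and \cite{SS10}.
The following three criteria are standard.

\begin{lem}\label{l-qFs}
Let $X$ be a smooth projective variety of dimension $n$.
If $H^{n-1}(X,B_m\Omega^1_X\otimes\omega_X)=0$, then $X$ is $m$-quasi-$F$-split.
\end{lem}

\begin{proof}
By Serre duality, we get $\Ext^1(B_m\Omega^1_X,\MO_X)=0$. Hence \eqref{e-Q} splits.
\end{proof}

\begin{lem}[Fedder--Watanabe \cite{FW89}]\label{l-FW}
Let $A$ be an ample Cartier divisor on a smooth projective variety $X$ of dimension $n\geq 1$.
Assume that
\begin{enumerate}
\item $H^j(X,\MO_X(mA))=0$ for $0<j<n$ and $m\in\Z$,
\item $H^n(X,\MO_X(mA))=0$ for $m\geq 0$, and
\item $F\colon H^n(X,\MO_X(-mA))\to H^n(X,\MO_X(-pmA))$ is injective for $m>0$.
\end{enumerate}
Then $R\coloneqq R(X,A)$ is $F$-rational.
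\end{lem}

\begin{proof}
By (1), $R$ is Cohen--Macaulay.
It is regular outside the irrelevant ideal $\m$.
Hence the tight closure of zero in $H^{n+1}_\m(R)=\bigoplus_{m\in\Z}H^n(X,\MO_X(mA))$ is a graded Frobenius-stable submodule of finite length.
By (2) and (3), the Frobenius iterates of a nonzero homogeneous element of $H^{n+1}_\m(R)$ are nonzero and have mutually distinct degrees.
Therefore, this submodule is zero.
\end{proof}

\begin{lem}\label{l-GFR}
An $F$-split smooth Fano variety $X$ is globally $F$-regular.
\end{lem}

\begin{proof}
Frobenius is injective on the cohomology of every invertible sheaf, and Kodaira vanishing holds on $X$.
Then $R(X,-K_X)$ is $F$-rational by Lemma \ref{l-FW}.
Since this ring is Gorenstein, it is strongly $F$-regular (\cite{HH89}, \cite{HH94}).
This implies that $X$ is globally $F$-regular \cite[Theorem 3.10]{Smi00}.
\end{proof}

\section{Resolutions of cotangent sheaves}\label{s-resolution}

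In this section and the next one, we work in the following setting.
No liftability is assumed.

\begin{nota}\label{n-setting}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over $k$, where the characteristic of $k$ is either zero or $p>n$.
Let $H$ be an ample Cartier divisor such that $|H|$ is base point free.
Set $R\coloneqq R(X,H)$ and $\m\coloneqq R_{>0}$.

Fix $x_0,\ldots,x_n\in R_1$ without common zeros on $X$.
They define a finite morphism $X\to\P^n$, and $R$ is a finite module over the polynomial ring $S\coloneqq k[x_0,\ldots,x_n]$.
The affine open subsets $X_u\coloneqq\{x_u\neq 0\}$ cover $X$, and we have
\begin{equation}\label{e-chart}
R[x_u^{-1}]=\MO_X(X_u)[x_u,x_u^{-1}].
\end{equation}
In particular, each $R[x_u^{-1}]$ is smooth over $k$.
For a graded $R$-module $M$, let $\widetilde M$ be the associated sheaf on $X$.
The functor $M\mapsto\widetilde M$ is exact and sends $R(-d)$ to $\MO_X(-dH)$.
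\end{nota}

\subsection{Syzygies of the residue field}

\begin{dfn}
Let $w$ and $\sigma$ be positive integers.
We say that $R$ is {\em $(w,\sigma)$-bounded} if
\[
\Tor^R_{e+1}(k,k)_d=0\qquad\text{for all } e\geq 0 \text{ and } d>w+e\sigma.
\]
\end{dfn}

For example, $R$ is $(1,1)$-bounded if and only if $R$ is Koszul.
For standard graded rings, estimates like the following one belong to the theory of Backelin's rate (cf.\ \cite{Bac86}, \cite{ACI10}).

\begin{lem}\label{l-Tor}
Assume that $\MO_X$ is $s$-regular with respect to $H$ for an integer $s\geq 1$.
Then the following hold.
\begin{enumerate}
\item The $k$-algebra $R$ is generated in degrees $\leq s$.
\item If the $k$-algebra $R$ is generated in degrees $\leq w$, then $R$ is $(w,s)$-bounded.
\end{enumerate}
In particular, $R$ is $(s,s)$-bounded.
\end{lem}

\begin{proof}
We have $H^0_\m(R)=H^1_\m(R)=0$ and $H^{j+1}_\m(R)_m=H^j(X,\MO_X(mH))$ for $j>0$.
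Hence $\reg_S R\leq s$.
Applying \eqref{e-reg} to $0\to\m\to R\to k\to 0$, we get $\reg_S\m\leq s$.
Then the ideal $\m$ is generated in degrees $\leq s$, which proves (1).

Let us prove (2).
Set $M_1\coloneqq\m$, and define $M_2,M_3,\ldots$ by exact sequences
\[
0\to M_{l+1}\to G_l\to M_l\to 0,
\]
where $G_l\to M_l$ is a minimal graded free cover over $R$.
Then $G_l\otimes_Rk\simeq\Tor^R_l(k,k)$.
It suffices to show that $M_{e+1}$ is generated in degrees $\leq w+es$ over $R$.
The case $e=0$ holds by assumption.

Note that if $M_l$ is generated in degrees $\leq t$ over $R$, then $\reg_S G_l\leq t+s$.
By \eqref{e-reg}, we first obtain
\[
\reg_S M_2\leq\max\{w+s,\ s+1\}=w+s.
\]
For $l\geq 2$, we may take $t=\reg_S M_l$, and hence
\[
\reg_S M_{l+1}\leq\max\{\reg_S M_l+s,\ \reg_S M_l+1\}=\reg_S M_l+s.
\]
Therefore, $\reg_S M_{e+1}\leq w+es$ for every $e\geq 1$, as required.
\end{proof}

\subsection{Hochschild complexes}

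\begin{dfn}\label{d-type}
Fix integers $w\geq 0$ and $\sigma\geq 1$.
We say that a locally free sheaf $\cV$ on $X$ is {\em of type $(w,\sigma)$} if there exists a complex $\cdots\to\cV_2\to\cV_1\to\cV_0\to 0$ such that
\begin{enumerate}
\item each $\cV_e$ is a finite direct sum of sheaves $\MO_X(-dH)$ with $d\leq w+e\sigma$, and
\item $\cH_0(\cV_\bullet)\simeq\cV$ and $\cH_e(\cV_\bullet)=0$ for $1\leq e\leq n-1$.
\end{enumerate}
\end{dfn}

We grade $\Omega^1_{R/k}$ by $\deg(df)=\deg f$, and let $\cP$ be the sheaf on $X$ associated with $\Omega^1_{R/k}$.
By \eqref{e-chart}, we have $\cP|_{X_u}=\Omega^1_{X_u}\oplus\MO_{X_u}\,dx_u/x_u$.
The Euler derivation $df\mapsto(\deg f)f$ induces an exact sequence
\begin{equation}\label{e-Euler}
0\to\Omega^1_X\to\cP\xrightarrow{\ \epsilon\ }\MO_X\to 0.
\end{equation}

The next proposition is the main step.
The operator $\psi$ in its proof is the classical Adams operation on the Hochschild complex (cf.\ \cite{Bar68}, \cite{GS91}, \cite[Section 4.5]{Lod98}).
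In characteristic zero, the summand that we use is the Harrison complex.

\begin{prop}\label{p-Harrison}
If $R$ is $(w,\sigma)$-bounded, then $\cP$ is of type $(w,\sigma)$.
\end{prop}

\begin{proof}
Let $C_\bullet$ be the normalised Hochschild complex of $R$ over $k$.
Thus $C_l=R\otimes_k\m^{\otimes l}$, where the tensor products are taken over $k$, and the differential is the $R$-linear map
\begin{align*}
[a_1|\cdots|a_l]\mapsto{}& a_1[a_2|\cdots|a_l]+\sum_{u=1}^{l-1}(-1)^u[a_1|\cdots|a_ua_{u+1}|\cdots|a_l]\\
&+(-1)^la_l[a_1|\cdots|a_{l-1}].
\end{align*}
Each $C_l$ is a non-negatively graded free $R$-module whose graded pieces are finite-dimensional over $k$.
We use the following facts, which hold in any characteristic.
\begin{enumerate}
\item[(a)] $C_\bullet\otimes_Rk$ is the reduced bar complex of $R$, so that $H_l(C_\bullet\otimes_Rk)\simeq\Tor^R_l(k,k)$.
\item[(b)] The shuffle product $\mu\colon C_\bullet\otimes_RC_\bullet\to C_\bullet$ and the deconcatenation
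\[
\Delta\colon C_\bullet\to C_\bullet\otimes_RC_\bullet,\qquad
[a_1|\cdots|a_l]\mapsto\sum_{u=0}^l[a_1|\cdots|a_u]\otimes[a_{u+1}|\cdots|a_l]
\]
make $C_\bullet$ a graded-commutative differential graded Hopf algebra over $R$ (\cite{GS91}, \cite[Section 4.2]{Lod98}).
\item[(c)] $H_1(C_\bullet)\simeq\Omega^1_{R/k}$.
For each $u$, the $R[x_u^{-1}]$-algebra $H_*(C_\bullet)[x_u^{-1}]$ is the exterior algebra on $H_1(C_\bullet)[x_u^{-1}]$.
Indeed, Hochschild homology commutes with localisation, and we may apply the Hochschild--Kostant--Rosenberg theorem \cite[Theorem 3.4.4]{Lod98} to the smooth algebra $R[x_u^{-1}]$.
\end{enumerate}

\medskip
\noindent\textbf{Step 1: A direct summand of $C_\bullet$.}\,\,
If $k$ is of characteristic zero, then set $g\coloneqq 2$.
Otherwise, let $g$ be a positive integer which is a primitive root modulo $p$.
By $p>n\geq 2$, the following holds in $k$:
\begin{equation}\label{e-g}
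g^l\neq g\qquad\text{for } l\in\{0,2,3,\ldots,n\}.
\end{equation}
Consider the composition
\[
\psi\colon C_\bullet\to\underbrace{C_\bullet\otimes_R\cdots\otimes_RC_\bullet}_{g}\to C_\bullet
\]
of the iterated coproduct and the iterated product.
By (b), $\psi$ is an $R$-linear chain map which preserves the grading.
It is also a ring homomorphism, because $C_\bullet$ is graded-commutative.
It is the identity on $C_0$ and the multiplication by $g$ on $C_1$.

Decompose each graded piece of each $C_l$ into the generalised eigenspaces of $\psi$.
This decomposes $C_\bullet$ as a complex of graded $R$-modules.
Let $C'_\bullet$ be the summand with eigenvalue $g$.
Each $C'_l$ is a non-negatively graded projective $R$-module, and hence it is graded free.
By \eqref{e-g}, we have $C'_0=0$ and $H_1(C'_\bullet)=H_1(C_\bullet)\simeq\Omega^1_{R/k}$.
By (c), $\psi$ acts on $H_l(C_\bullet)[x_u^{-1}]$ as the multiplication by $g^l$.
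Again by \eqref{e-g}, we obtain
\begin{equation}\label{e-exact}
H_l(C'_\bullet)[x_u^{-1}]=0\qquad\text{for } 2\leq l\leq n \text{ and } 0\leq u\leq n.
\end{equation}

\medskip
\noindent\textbf{Step 2: Passing to a minimal complex.}\,\,
For each $l$, choose a homogeneous basis of a graded complement of the cycles in $C'_l\otimes_Rk$, and lift it to homogeneous elements of $C'_l$.
These lifts and their boundaries are linearly independent modulo $\m$, and hence they form a part of a homogeneous basis of $C'_\bullet$.
They span an acyclic subcomplex.
Let $L_\bullet$ be the quotient of $C'_\bullet$ by this subcomplex.
Then $L_\bullet$ is a complex of graded free $R$-modules, $C'_\bullet\to L_\bullet$ is a quasi-isomorphism, and
\[
L_l\otimes_Rk\simeq H_l(C'_\bullet\otimes_Rk).
\]
By (a), the right hand side is a direct summand of $\Tor^R_l(k,k)$.
Therefore, $L_{e+1}$ is a finite direct sum of modules $R(-d)$ with $d\leq w+e\sigma$.

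Set $\cV_e\coloneqq\widetilde{L_{e+1}}$.
By $L_0=0$, we have $\cH_0(\cV_\bullet)\simeq\cP$.
By \eqref{e-exact}, we have $\cH_e(\cV_\bullet)=0$ for $1\leq e\leq n-1$.
This completes the proof.
\end{proof}

\section{Effective Bott vanishing}\label{s-Bott}

We keep Notation \ref{n-setting}.

\begin{dfn}
Let $N$ be an integer.
We say that a Cartier divisor $D$ on $X$ is {\em $N$-positive} if $H^l(X,\MO_X(D-dH))=0$ for all integers $l>0$ and $d\leq N$.
\end{dfn}

\begin{rem}\label{r-Kodaira}
Assume that Kodaira vanishing holds on $X$.
\begin{enumerate}
\item If $D-K_X-NH$ is ample, then $D$ is $N$-positive.
\item If $(s-n)H-K_X$ is ample, then $\MO_X$ is $s$-regular with respect to $H$.
\end{enumerate}
\end{rem}

\begin{lem}\label{l-type}
Let $\cV$ and $\cV'$ be locally free sheaves of types $(w,\sigma)$ and $(w',\sigma)$, respectively.
Then the following hold.
\begin{enumerate}
\item $\cV\otimes\cV'$ is of type $(w+w',\sigma)$.
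\item If $1\leq j\leq n$ and $D$ is $(w+(n-j)\sigma)$-positive, then $H^j(X,\cV(D))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take complexes $\cV_\bullet$ and $\cV'_\bullet$ as in Definition \ref{d-type}.
Set $\cZ_{-1}\coloneqq\cV$.
By Definition \ref{d-type}(2), we inductively obtain exact sequences of locally free sheaves
\begin{equation}\label{e-syz}
0\to\cZ_e\to\cV_e\to\cZ_{e-1}\to 0\qquad(0\leq e\leq n).
\end{equation}

These sequences split locally.
Hence $\cV_\bullet$ is locally a direct sum of $\cV$ placed in degree zero, a contractible complex, and a complex concentrated in degrees $\geq n$.
The same holds for $\cV'_\bullet$.
Then $\cV_\bullet\otimes\cV'_\bullet$ satisfies Definition \ref{d-type}(2) for $\cV\otimes\cV'$.
Its $e$-th term is a direct sum of sheaves $\MO_X(-dH)$ with $d\leq w+w'+e\sigma$.
Thus (1) holds.

In the situation of (2), we have $H^{j+e}(X,\cV_e(D))=0$ for $0\leq e\leq n-j$.
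Then \eqref{e-syz} induces injections
\[
H^j(X,\cV(D))\hookrightarrow H^{j+1}(X,\cZ_0(D))\hookrightarrow\cdots\hookrightarrow H^{n+1}(X,\cZ_{n-j}(D))=0.\qedhere
\]
\end{proof}

\begin{prop}\label{p-Bott}
Assume that $R$ is $(w,\sigma)$-bounded.
Fix $0\leq i\leq n$, $1\leq j\leq n$, and a Cartier divisor $D$.
\begin{enumerate}
\item If $w\geq 2$ and $D$ is $(iw+(n-j)\sigma)$-positive, then $H^j(X,\Omega^i_X(D))=0$.
\item If $i<n$ and $D$ is $((i+1)w+(n-j)\sigma)$-positive, then there is an injection
\[
H^j(X,\Omega^i_X(D))\hookrightarrow H^{j+1}(X,\Omega^{i+1}_X(D)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Since $n!$ is invertible in $k$, the sheaf $\bigwedge^l\cV$ is a direct summand of $\cV^{\otimes l}$ for every locally free sheaf $\cV$ and every $l\leq n$.

Let us prove (1).
The elements $dx_0,\ldots,dx_n$ define $\delta\colon\MO_X(-H)^{\oplus(n+1)}\to\cP$.
The composition $\epsilon\circ\delta$ is given by $(x_0,\ldots,x_n)$, and hence it is surjective.
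Set $\cM\coloneqq\Ker(\epsilon\circ\delta)$.
The Koszul complex of $x_0,\ldots,x_n$ gives a resolution of $\cM$ whose $e$-th term is a direct sum of copies of $\MO_X(-(e+2)H)$.
By $w\geq 2$ and $\sigma\geq 1$, the sheaf $\cM$ is of type $(w,\sigma)$.
So is $\cP$ (Proposition \ref{p-Harrison}).

By \eqref{e-Euler}, the sum of the inclusion $\Omega^1_X\to\cP$ and $\delta$ yields an exact sequence
\[
0\to\cM\to\cE\coloneqq\Omega^1_X\oplus\MO_X(-H)^{\oplus(n+1)}\to\cP\to 0.
\]
Then $\cE^{\otimes i}$ has a filtration whose graded pieces are of the form $\cM^{\otimes u}\otimes\cP^{\otimes(i-u)}$.
Each of them is of type $(iw,\sigma)$ by Lemma \ref{l-type}(1).
It follows from Lemma \ref{l-type}(2) that $H^j(X,\cE^{\otimes i}(D))=0$.
Since $\Omega^i_X$ is a direct summand of $\cE^{\otimes i}$, we obtain (1).

Let us prove (2).
By \eqref{e-Euler}, we have an exact sequence
\[
0\to\Omega^{i+1}_X\to{\textstyle\bigwedge^{i+1}}\cP\to\Omega^i_X\to 0.
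\]
The middle term is a direct summand of $\cP^{\otimes(i+1)}$, which is of type $((i+1)w,\sigma)$.
Hence $H^j(X,(\bigwedge^{i+1}\cP)(D))=0$ by Lemma \ref{l-type}(2), and the connecting homomorphism is injective.
\end{proof}

\begin{nota}\label{n-N}
Assume that $R$ is $(w,\sigma)$-bounded.
For $0\leq i\leq n-1$, we set
\[
N_i\coloneqq
\begin{cases}
i(w+\sigma)&\text{if } w\geq 2,\\
i(w+\sigma)+1&\text{if } w=1.
\end{cases}
\]
Note that $N_0<N_1<\cdots<N_{n-1}$.
\end{nota}

\begin{cor}\label{c-middle}
We use Notation \ref{n-N}.
Assume that Akizuki--Nakano vanishing holds on $X$.
If $0\leq i\leq n-1$ and $D$ is an ample $N_i$-positive Cartier divisor, then $H^{n-i}(X,\Omega^i_X(D))=0$.
\end{cor}

\begin{proof}
Set $j\coloneqq n-i$.
If $w\geq 2$, then apply Proposition \ref{p-Bott}(1).
If $w=1$, then apply Proposition \ref{p-Bott}(2), where the target vanishes by $(i+1)+(j+1)>n$.
\end{proof}

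\section{$F$-splitting and quasi-$F$-splitting}

Throughout this section, we use Notation \ref{n-setting} and Notation \ref{n-N}.
Moreover, we assume that $k$ is of characteristic $p>n$ and $X$ lifts to $W_2(k)$.
Then Akizuki--Nakano vanishing holds on $X$ (Theorem \ref{t-DI}).
The induction in the next lemma is due to Hara \cite{Har98}.
Its use for quasi-$F$-splitting comes from \cite[Theorem F]{KTTWYY}.

\begin{lem}\label{l-Cartier}
Fix $1\leq c\leq n$.
Let $A$ be an ample Cartier divisor such that $pA$ is $N_{n-c}$-positive.
Then
\[
H^{n-c}(X,Z_1\Omega^c_X\otimes\MO_X(-A))=H^{n-c}(X,B_1\Omega^c_X\otimes\MO_X(-A))=0.
\]
\end{lem}

\begin{proof}
We use descending induction on $c$, where cohomology of negative degree is understood to be zero.
By \eqref{e-Z} and the projection formula, we have an exact sequence
\begin{multline*}
H^{n-c-1}(X,B_1\Omega^{c+1}_X\otimes\MO_X(-A))\to H^{n-c}(X,Z_1\Omega^c_X\otimes\MO_X(-A))\\
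\to H^{n-c}(X,\Omega^c_X(-pA)).
\end{multline*}
The first term is zero: this is clear for $c=n$, and follows from the induction hypothesis and $N_{n-c-1}<N_{n-c}$ for $c<n$.
The last term is dual to $H^c(X,\Omega^{n-c}_X(pA))$, which is zero by Corollary \ref{c-middle}.
Hence the middle term is zero.

By \eqref{e-B}, we have another exact sequence
\begin{multline*}
H^{n-c-1}(X,\Omega^c_X(-A))\to H^{n-c}(X,B_1\Omega^c_X\otimes\MO_X(-A))\\
\to H^{n-c}(X,Z_1\Omega^c_X\otimes\MO_X(-A))=0.
\end{multline*}
Its first term is zero by Akizuki--Nakano vanishing, and we are done.
\end{proof}

\begin{prop}\label{p-injective}
Let $A$ be an ample Cartier divisor such that $pA$ is $N_{n-1}$-positive.
Then $F\colon H^n(X,\MO_X(-A))\to H^n(X,\MO_X(-pA))$ is injective.
\end{prop}

\begin{proof}
By \eqref{e-F}, its kernel is a quotient of $H^{n-1}(X,B_1\Omega^1_X\otimes\MO_X(-A))$.
This group vanishes by Lemma \ref{l-Cartier} with $c=1$.
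\end{proof}

\begin{thm}\label{t-Fano}
Let $r$ be a positive rational number such that $-K_X-rH$ is nef.
Then the following hold.
\begin{enumerate}
\item If $r(p+1)>N_{n-1}$, then $X$ is globally $F$-regular.
\item If $n\geq 3$ and $r(p+1)>N_{n-2}$, then $X$ is $2$-quasi-$F$-split.
\end{enumerate}
\end{thm}

\begin{proof}
Note that $-K_X$ is ample.
For integers $q>0$ and $N$, we have
\[
-qK_X-K_X-NH=(q+1)(-K_X-rH)+(r(q+1)-N)H.
\]
By Remark \ref{r-Kodaira}(1), we get the following implication:
\begin{equation}\label{e-positive}
r(q+1)>N\quad\Longrightarrow\quad -qK_X \text{ is $N$-positive.}
\end{equation}

Let us prove (1).
By \eqref{e-positive}, we may apply Lemma \ref{l-Cartier} to $(c,A)=(1,-K_X)$.
We obtain $H^{n-1}(X,B_1\Omega^1_X\otimes\omega_X)=0$.
Then $X$ is $F$-split (Lemma \ref{l-qFs}), and hence globally $F$-regular (Lemma \ref{l-GFR}).

Let us prove (2).
By \eqref{e-positive}, $-pK_X$ is $N_{n-2}$-positive.
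It follows from $p>n\geq 3$ that
\[
r(p^2+1)\geq 2r(p+1)>2N_{n-2}\geq N_{n-1},
\]
and hence $-p^2K_X$ is $N_{n-1}$-positive.
Applying Lemma \ref{l-Cartier} to $(c,A)=(2,-K_X)$ and $(c,A)=(1,-pK_X)$, we get
\[
H^{n-2}(X,B_1\Omega^2_X\otimes\omega_X)=0\qquad\text{and}\qquad H^{n-1}(X,Z_1\Omega^1_X\otimes\omega_X^{\otimes p})=0.
\]
Then \eqref{e-Z} with $(m,i)=(2,1)$ implies $H^{n-1}(X,Z_2\Omega^1_X\otimes\omega_X)=0$.
We also have $H^{n-2}(X,\Omega^1_X\otimes\omega_X)=0$ by Akizuki--Nakano vanishing.
Therefore, \eqref{e-B} gives $H^{n-1}(X,B_2\Omega^1_X\otimes\omega_X)=0$.
By Lemma \ref{l-qFs}, $X$ is $2$-quasi-$F$-split.
\end{proof}

\section{Proofs of the main theorems}

In each of the main theorems, the assumptions imply $p>n$ when the characteristic is positive.
Hence a lift to $W_2(k)$ allows us to use Theorem \ref{t-DI} and Remark \ref{r-Kodaira}.

\begin{proof}[Proof of Theorem \ref{intro-main}]
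Set $H\coloneqq-aK_X$ and $r\coloneqq 1/a$.
By Remark \ref{r-Kodaira}(2), $\MO_X$ is $n$-regular with respect to $H$.
Then $R(X,H)$ is $(n,n)$-bounded (Lemma \ref{l-Tor}), so that $N_i=2ni$.
The assertion follows from Theorem \ref{t-Fano}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-equiv}]
The implication (1) $\Rightarrow$ (2) is clear, and (2) $\Rightarrow$ (3) is Theorem \ref{t-DI}.
We get (3) $\Rightarrow$ (4), because $H^2(X,T_X)$ is dual to $H^{n-2}(X,\Omega^1_X(K_X))$.
If (4) holds, then $X$ has a formal lift over $W(k)$.
Its relative anti-canonical sheaf is ample, and hence Grothendieck's existence theorem gives (1).

We have (2) $\Rightarrow$ (7) by Theorem \ref{intro-main}, and (7) $\Rightarrow$ (6) $\Rightarrow$ (5) by definition.
Finally, (5) $\Rightarrow$ (2) holds for every smooth variety (\cite{Yob19}, \cite{AZ21}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-refined}]
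In each case, we apply Theorem \ref{t-Fano}.

(1) Set $s\coloneqq n+1-r\geq 2$.
Since $(s-n)H-K_X\sim H$ is ample, $\MO_X$ is $s$-regular with respect to $H$.
Then $R(X,H)$ is $(s,s)$-bounded, and $N_i=2i(n+1-r)$.

(2) Set $H\coloneqq-K_X$ and $r\coloneqq 1$.
By Lemma \ref{l-Tor}(2), $R$ is $(w,n)$-bounded.
Then $N_i\leq i(n+w)+1$.
Hence $p>i(n+w)$ implies $p+1>N_i$.

(3) Since $R$ is generated in degree one, $|-K_X|$ is base point free.
Set $H\coloneqq-K_X$ and $r\coloneqq 1$.
As $R$ is $(1,1)$-bounded, we have $N_{n-1}=2n-1<p+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-F-rational}]
By assumption, $\MO_X$ is $n$-regular with respect to $H$.
Then $R(X,H)$ is $(n,n)$-bounded, and $N_{n-1}=2n(n-1)$.
It is enough to verify the conditions of Lemma \ref{l-FW} for $A=H$.
The first two follow from our assumption and Kodaira vanishing.
Fix $m>0$.
If $d\leq 2n(n-1)$, then $pm-d\geq 0$, and hence $H^l(X,\MO_X(pmH-dH))=0$ for $l>0$.
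In other words, $pmH$ is $N_{n-1}$-positive.
Then the third condition holds by Proposition \ref{p-injective}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-injective} and Theorem \ref{intro-Bott}]
Kodaira vanishing holds on $X$ in both settings.
By Remark \ref{r-Kodaira}(2) and Lemma \ref{l-Tor}, $R(X,H)$ is $(s,s)$-bounded.

In Theorem \ref{intro-injective}, we have $N_{n-1}=2(n-1)s$, and $pA$ is $N_{n-1}$-positive by Remark \ref{r-Kodaira}(1).
We may apply Proposition \ref{p-injective}.

In Theorem \ref{intro-Bott}, we may assume that $i\leq n$ and $j\leq n$.
Then $D$ is $(is+(n-j)s)$-positive, and we may apply Proposition \ref{p-Bott}(1).
\end{proof}

We now recover the three-dimensional result mentioned in the Introduction.

\begin{cor}[{cf.\ \cite[Theorem 1.1]{Tan26}}]\label{c-threefold}
A smooth Fano threefold $X$ is globally $F$-regular if $p>11$, and $2$-quasi-$F$-split if $p>5$.
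\end{cor}

\begin{proof}
If the Picard group is not generated by $\omega_X$, then $X$ is $F$-split for $p>5$ \cite[Theorem G]{KT2}, and we may apply Lemma \ref{l-GFR}.
Otherwise, $|-K_X|$ is base point free \cite{Tan23}.
Since $X$ lifts to $W(k)$ \cite[Theorem A]{KT2}, the assertion follows from Theorem \ref{intro-main} with $(n,a)=(3,1)$.
\end{proof}

\section{Examples}

In this section, we first discuss the optimality of our bounds.
The following varieties generalise the Fermat threefolds in \cite[Section 8]{KT2}.

\begin{example}[Cyclic covers of Fermat type]\label{e-Fermat}
Fix integers $n\geq 2$, $m\geq 2$, and $w\geq 1$.
Set $d\coloneqq mw$, and assume that $p\nmid d$ and $r\coloneqq n+1+w-d>0$.
Take
\[
X\coloneqq\{f=0\}\subset\P(1,\ldots,1,w),\qquad f\coloneqq x_0^d+\cdots+x_n^d+y^m,
\]
where $\deg x_u=1$ and $\deg y=w$.
Then $X$ is a smooth cyclic cover of $\P^n$ which lifts to $W(k)$.
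For the pullback $H$ of a hyperplane, we have $-K_X\sim rH$ and $R(X,H)=k[x_0,\ldots,x_n,y]/(f)$.

Set $I\coloneqq(x_0^p,\ldots,x_n^p,y^p)$.
We use the following two criteria.
\begin{itemize}
\item If $f^{p-1}\in I$, then neither $R(X,H)$ nor $X$ is $F$-split (\cite[Proposition 2.1]{Fed83}, cf.\ \cite[Proposition A.8]{KTY}).
\item If $f^{p-2}\in I$, then $X$ is not quasi-$F$-split \cite[Corollary 4.19(i), Proposition A.8]{KTY}.
\end{itemize}

Assume that $p=dc-1$ for an integer $c>0$.
If a monomial $x_0^{db_0}\cdots x_n^{db_n}y^{mb}$ is not contained in $I$, then $b_u\leq c-1$ and $b\leq wc-1$.
Hence
\[
b_0+\cdots+b_n+b\leq(n+1)(c-1)+wc-1=p-1+rc-n.
\]
Therefore, $f^{p-1}\in I$ if $rc\leq n-1$, and $f^{p-2}\in I$ if $rc\leq n-2$.
In other words, the following hold.
\begin{enumerate}
\item[(i)] If $r(p+1)\leq(n-1)d$, then $X$ is not $F$-split.
\item[(ii)] If $r(p+1)\leq(n-2)d$, then $X$ is not quasi-$F$-split.
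\end{enumerate}
\end{example}

\begin{example}[Optimality]\label{e-sharp}
We specialise Example \ref{e-Fermat}.
\begin{enumerate}
\item Take $m=2$ and $w=n$, so that $r=1$ and $d=2n$.
Then $X$ is not $F$-split if $p=2n(n-1)-1$, e.g.,
\[
(n,p)=(3,11),\ (4,23),\ (6,59),\ (7,83).
\]
In this case, the Gorenstein ring $R(X,H)$ is not $F$-rational, although it satisfies all the assumptions of Theorem \ref{intro-F-rational} except for the one on $p$.
Similarly, $X$ is not quasi-$F$-split if $p=2n(n-2)-1$, e.g.,
\[
(n,p)=(3,5),\ (5,29),\ (6,47).
\]
\item Take $m=2$, so that $d=2(n+1-r)$.
Then the conditions in (i) and (ii) are exactly the negations of the inequalities in Theorem \ref{intro-refined}(1).
Equality holds in (i) for $(n,p)=(2r+1,4r+7)$, and in (ii) for $(n,p)=(2r+2,4r+11)$.
Each case occurs for infinitely many $n$, because there are infinitely many primes $p\equiv 3\pmod 4$.
\item Take a positive divisor $w$ of $n$ and set $m\coloneqq n/w+1$.
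Then $r=1$, $d=n+w$, and the anti-canonical ring is generated in degrees $\leq w$.
Hence the two conclusions of Theorem \ref{intro-refined}(2) fail for $p=(n-1)(n+w)-1$ and $p=(n-2)(n+w)-1$, respectively.
\item Let $X$ be as in (1) with $p=2n(n-1)-1$.
Set $s\coloneqq n$ and $D\coloneqq-pK_X$.
By Theorem \ref{intro-Bott}, we have $H^{n-i}(X,\Omega^i_X(D))=0$ for $0\leq i\leq n-2$.
Since $X$ is not $F$-split, the proof of Lemma \ref{l-Cartier} shows that $H^1(X,\Omega^{n-1}_X(D))\neq 0$.
For $(i,j)=(n-1,1)$, we have $D-K_X-s(n+i-j)H\sim 0$.
Thus the ampleness of this divisor in Theorem \ref{intro-Bott} can not be replaced by nefness.
\end{enumerate}
\end{example}

\begin{example}[$p\geq 5$, non-$F$-split]\label{e-every-p}
Fix any prime $p\geq 5$.
Let $c$ be the largest positive integer satisfying $(2c-1)^2<p$, and set $n\coloneqq\lfloor(p-1)/(2c)\rfloor+1$.
By $\sqrt p-1<2c<\sqrt p+1$, we have
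\[
\sqrt p-1<n<\sqrt p+2.
\]
In particular, $2\leq n<p$.
Let $X$ be as in Example \ref{e-Fermat} with $m=2$ and $w=n$.
If $x_0^{2nb_0}\cdots x_n^{2nb_n}y^{2b}\notin I$, then $b\leq(p-1)/2$, and $b_u\leq c-1$ by $2nc>p-1$.
It follows from $4c(c-1)<p-1$ that
\[
b_0+\cdots+b_n\leq(n+1)(c-1)\leq\Bigl(\frac{p-1}{2c}+2\Bigr)(c-1)<\frac{p-1}{2}.
\]
Hence $f^{p-1}\in I$, and $X$ is not $F$-split.
Therefore, the bound in Theorem \ref{intro-main}(1) for $a=1$ can not be replaced by a function of subquadratic growth in $n$.
\end{example}

We conclude with two further applications.

\begin{example}[Complete intersections in toric or flag varieties]
Let $P$ be a smooth projective toric variety, or a flag variety with reduced stabiliser.
Let $X=D_1\cap\cdots\cap D_c$ be a smooth Fano variety of dimension $n=\dim P-c\geq 3$, where $D_1,\ldots,D_c$ and $-K_P-\sum_uD_u$ are nef divisors on $P$.
The variety $P$ and its invertible sheaves lift to $W(k)$.
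Moreover, a nef invertible sheaf on $P$ is globally generated and has no higher cohomology.
Hence $X$ lifts to $W(k)$ and $|-K_X|$ is base point free.
By Theorem \ref{intro-main}, $X$ is globally $F$-regular if $p>2n(n-1)$.
This bound is independent of $P$, $c$, and the $D_u$, and $X$ need not be general.
\end{example}

\begin{example}[Nef anti-canonical divisors]
Let $X$ be a smooth projective variety of dimension $n\geq 2$ which lifts to $W_2(k)$.
Assume that $-K_X$ is nef, e.g., $X$ is Calabi--Yau.
Let $H$ be an ample Cartier divisor such that $|H|$ is base point free.
Then we may take $s=n+1$ in Theorem \ref{intro-injective}.
Therefore, if $p>2(n^2-1)$, then Frobenius is injective on $H^n(X,\MO_X(-mH))$ for every $m>0$.
\end{example}

\begin{thebibliography}{KTTWYY}

\bibitem[AZ21]{AZ21}
P.~Achinger and M.~Zdanowicz, \emph{Serre--Tate theory for Calabi--Yau varieties}, J. Reine Angew. Math. \textbf{780} (2021), 139--196.

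\bibitem[ACI10]{ACI10}
L.~L.~Avramov, A.~Conca, and S.~B.~Iyengar, \emph{Free resolutions over commutative Koszul algebras}, Math. Res. Lett. \textbf{17} (2010), 197--210.

\bibitem[Bac86]{Bac86}
J.~Backelin, \emph{On the rates of growth of the homologies of Veronese subrings}, Lecture Notes in Math., vol.~1183, Springer, 1986, 79--100.

\bibitem[Bar68]{Bar68}
M.~Barr, \emph{Harrison homology, Hochschild homology and triples}, J. Algebra \textbf{8} (1968), 314--323.

\bibitem[BS15]{BS15}
B.~Bhatt and A.~K.~Singh, \emph{The $F$-pure threshold of a Calabi--Yau hypersurface}, Math. Ann. \textbf{362} (2015), 551--567.

\bibitem[DI87]{DI87}
P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

\bibitem[Fed83]{Fed83}
R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983), 461--480.

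\bibitem[Fed87]{Fed87}
R.~Fedder, \emph{$F$-purity and rational singularity in graded complete intersection rings}, Trans. Amer. Math. Soc. \textbf{301} (1987), 47--62.

\bibitem[FW89]{FW89}
R.~Fedder and K.-i.~Watanabe, \emph{A characterization of $F$-regularity in terms of $F$-purity}, Math. Sci. Res. Inst. Publ., vol.~15, Springer, 1989, 227--245.

\bibitem[GS91]{GS91}
M.~Gerstenhaber and S.~D.~Schack, \emph{The shuffle bialgebra and the cohomology of commutative algebras}, J. Pure Appl. Algebra \textbf{70} (1991), 263--272.

\bibitem[Har98]{Har98}
N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998), 981--996.

\bibitem[HH89]{HH89}
M.~Hochster and C.~Huneke, \emph{Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France \textbf{38} (1989), 119--133.

\bibitem[HH94]{HH94}
M.~Hochster and C.~Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. \textbf{346} (1994), 1--62.

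\bibitem[HS97]{HS97}
C.~Huneke and K.~E.~Smith, \emph{Tight closure and the Kodaira vanishing theorem}, J. Reine Angew. Math. \textbf{484} (1997), 127--152.

\bibitem[KTTWYY]{KTTWYY}
T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko, and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry}, arXiv:2208.08016.

\bibitem[KTY]{KTY}
T.~Kawakami, T.~Takamatsu, and S.~Yoshikawa, \emph{Fedder type criteria for quasi-$F$-splitting}, arXiv:2204.10076.

\bibitem[KT-I]{KT1}
T.~Kawakami and H.~Tanaka, \emph{Liftability and vanishing theorems for Fano threefolds in positive characteristic I}, arXiv:2503.10236.

\bibitem[KT-II]{KT2}
T.~Kawakami and H.~Tanaka, \emph{Liftability and vanishing theorems for Fano threefolds in positive characteristic II}, arXiv:2404.04764.

\bibitem[Lod98]{Lod98}
J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Grundlehren Math. Wiss., vol.~301, Springer, 1998.

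\bibitem[MS97]{MS97}
V.~B.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997), 249--271.

\bibitem[SS10]{SS10}
K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010), 863--894.

\bibitem[Smi00]{Smi00}
K.~E.~Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. \textbf{48} (2000), 553--572.

\bibitem[Tan23]{Tan23}
H.~Tanaka, \emph{Fano threefolds in positive characteristic I}, arXiv:2308.08121.

\bibitem[Tan26]{Tan26}
H.~Tanaka, \emph{Frobenius splitting for Fano threefolds}, arXiv:2609.23639.

\bibitem[Tot19]{Tot19}
B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019), 751--771.

\bibitem[WW26]{WW26}
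J.~Waldron and J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.

\bibitem[Yob19]{Yob19}
F.~Yobuko, \emph{Quasi-Frobenius splitting and lifting of Calabi--Yau varieties in characteristic $p$}, Math. Z. \textbf{292} (2019), 307--316.

\end{thebibliography}

\end{document}
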